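# Stochastic quantization of a just renormalizable theory: the $T^4_5$ tensor field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Langevin equation of the rank five tensor field theory with quartic melonic interaction, a stochastic PDE which is critical for scaling. With the three usual counterterms, and along every renormalized trajectory, the cutoff solutions converge in probability for all times to a non-Gaussian process. They come down from infinity and mix exponentially fast, uniformly in the cutoff. It follows that the Gibbs measures and their stationary dynamics converge too.

## Introduction

Parisi and Wu [PW81] proposed to obtain a Euclidean field theory as the equilibrium of a Langevin equation. Regularity structures [H14] and paracontrolled calculus [GIP15] have made this a rigorous method for *super-renormalizable* theories, whose equations are subcritical. For $\phi^4_2$ and $\phi^4_3$ the solutions are global and even obey bounds independent of their initial condition [TW18, MW17, MoW20].

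A *just renormalizable* theory has a critical equation, to which these tools do not apply. Most critical equations analysed so far have Gaussian limits, for instance anisotropic KPZ, Burgers and the four-dimensional Anderson model [CET23, CGT24, DS26, GR26]. The main exception comes from a linear equation, the two-dimensional stochastic heat equation [CSZ23]; see also [B+26] for KPZ.

Rivasseau and Vignes-Tourneret [RV21] put forward the tensor field theory $T^4_5$ as the place where both constructive theory and stochastic quantization might cross this border. Tensor field theories [BR13] have an ordinary propagator and a non-local interaction. The super-renormalizable models $T^4_3$ and $T^4_4$ were constructed in [DR16, RV19]. Chandra and Ferdinand [CF23] solved their Langevin equations locally in time and proved tightness of the measures. A subcritical matrix analogue was solved globally in [SWW25]. The model $T^4_5$ is just renormalizable [ART15], and [RV21] gives strong evidence that it is asymptotically free beyond perturbation theory.

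We carry out the stochastic quantization of $T^4_5$. Theorem 1.2 states that the cutoff Langevin processes converge globally in time, come down from infinity, and have a spectral gap uniform in the cutoff. Their equilibrium converges to a non-Gaussian measure. We are not aware of an earlier result of this kind for a just renormalizable Bosonic theory. The limiting equation is not polynomial. The quartic interaction turns into infinitely many quadratic constraints, and the intermediate matrix field is their Lagrange multiplier.

The proof has two main steps. First we resum all divergent graphs. Melonic insertions change the Laplacian, and melonic chains produce a memory operator which we invert exactly. Every other term gains a power of the scale, or at least a factor of the running coupling. Then we use asymptotic freedom as a substitute for subcriticality. At scale $2^k$, the equation is a perturbation of size $k^{-1/2}$ of a deterministic dissipative flow. This is enough to pass a bound from each scale to the next lower one.

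Several ingredients come from earlier work. We subtract a Gaussian process as in [DPD03] and treat some products as random operators as in [CF23]. Maximum principles were used for coming down from infinity in [MoW20]. Closed melonic equations appear in [OPVW15, RV21], and were solved at small coupling for a related model in [LOR15]. Mixing is proved by asymptotic coupling [H02, RZZ17, BKS20].

Section 1 defines the model and states the theorem. Section 2 solves the melonic equation. Section 3 sets up the multiscale norms and the effective vertex, and Section 4 contains the Gaussian estimates. The non-perturbative bounds are proved in Section 5. The cutoff is removed in Section 6 and equilibrium is studied in Section 7. We use a cubic cutoff, as in [CF23], instead of the smooth one of [RV21]. The two assumptions made in [RV21] on the renormalization group flow are not needed. Complex couplings and Borel summability are not considered.

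## 1. The model

### 1.1. Tensors and their norms

Let $N=2^J$ and $\Lambda=\{-N,\dots,N\}$. Tuples are written in bold, and $|\mathbf n|=\max_i|n_i|$. A tensor is an element $T$ of $\mathbb C^{\Lambda^5}$, identified by Fourier series with a function on $U(1)^5$. Given a colour $c\in\{1,\dots,5\}$, we write $T_{a\mathbf p}$ for the entry with $c$-th index $a$ and other indices $\mathbf p\in\Lambda^4$. Put
$$M_c(T,T')_{ab}=\sum_{\mathbf p}T_{a\mathbf p}\bar T'_{b\mathbf p},\qquad M=(M_1,\dots,M_5),\qquad M(T)=M(T,T).$$
A five-tuple $\sigma$ of matrices acts on tensors by $\sigma T=\sum_c\sigma_cT$, where $\sigma_c$ acts on the $c$-th index.

We denote by $|A|$ the operator norm of a matrix, maximized over colours for a five-tuple. For a tensor we set $|T|=|M(T)|^{1/2}$. This is the largest operator norm of its five flattenings $(T_{a\mathbf p})$. Hence
$$|(A_1\otimes\dots\otimes A_5)T|\le|A_1|\cdots|A_5|\,|T|,\qquad |M(T,T')|\le|T||T'|,\qquad |T_{\mathbf n}|\le|T|\le\|T\|_2 .\tag{1.1}$$
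If $T$ is supported in $|\mathbf n|\le R$, then $\|T\|_2^2\le(2R+1)|T|^2$. So $|\cdot|$ dominates the Sobolev norm $H^s$ for every $s<-1/2$.

### 1.2. The bare model

For $Z_b,g_b>0$ and $m_b^2\in\mathbb R$, the action is
$$S(T)=Z_b\sum_{\mathbf n}(n_1^2+\dots+n_5^2+m_b^2)|T_{\mathbf n}|^2+\frac\lambda2\sum_c\operatorname{Tr}M_c(T)^2,\qquad\lambda=g_bZ_b^2 .$$
Let $\mu_N$ be the probability measure proportional to $e^{-S}dT$. Let $W_{\mathbf n}$, $\mathbf n\in\mathbb Z^5$, be independent two-sided complex Brownian motions with $\mathbb E|W_{\mathbf n}(t)|^2=|t|$. The Langevin equation
$$dT_{\mathbf n}=-\frac{\partial S}{\partial\bar T_{\mathbf n}}\,dt+\sqrt2\,dW_{\mathbf n},\qquad\mathbf n\in\Lambda^5,\tag{1.2}$$
is a confining diffusion in finite dimension. It has global solutions and is reversible for $\mu_N$.

### 1.3. Renormalized trajectories

The melonic two-point function of [RV21, Section 3.2] has the form $1/E(\mathbf n)$, where
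$$E(\mathbf n)=\sum_ce(n_c),\qquad e(a)=Z_b\Big(a^2+\frac{m_b^2}5\Big)+\lambda\rho(a),\qquad\rho(a)=\sum_{\mathbf p\in\Lambda^4}\frac1{E(a,\mathbf p)}.\tag{1.3}$$

**Definition 1.1 (Renormalized trajectory).** A sequence of bare parameters, indexed by $N$, is a *renormalized trajectory* if two conditions hold. The product $g_bZ_b$ converges in $(0,\infty)$. Equation (1.3) has positive solutions $e_N$ converging pointwise to a finite function $e_\infty$ with $0<e_\infty(0)<e_\infty(1)$.

This only asks that the melonic approximation have a non-trivial limit, and contains no smallness condition. Section 2 shows that such trajectories exist, and that $g_b$ is of order $1/\log N$ on each of them.

Define the stationary Gaussian process $X^N$ by
$$X_{\mathbf n}(t)=\sqrt2\int_{-\infty}^te^{-(t-s)E(\mathbf n)}dW_{\mathbf n}(s).$$
This makes sense for $N=\infty$ too. Regard $\rho$ as a diagonal matrix, and put $v=T-X$ and $\sigma=\lambda(M(T)-\rho)$. Then (1.2) is equivalent to
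$$(\partial_t+E)v=-\sigma(X+v),\qquad\lambda^{-1}\sigma=M(X+v)-\rho .\tag{1.4}$$
We shall see that $\lambda\to\infty$. The expected limit is therefore
$$dT=-(E+\sigma)T\,dt+\sqrt2\,dW,\qquad\lim_{R\to\infty}\mathcal M^R(T)=0,\tag{1.5}$$
where $R$ runs over powers of two and
$$\mathcal M^R_{c,ab}(T)=\sum_{|\mathbf p|\le R}\Big(T_{a\mathbf p}\bar T_{b\mathbf p}-\frac{\delta_{ab}}{E(a,\mathbf p)}\Big).$$
Definition 6.1 gives the precise meaning of (1.5).

**Theorem 1.2.** *Fix a renormalized trajectory and $s<-3/2$. The following holds for $N$ large, with constants independent of $N$.*

1. *(Coming down from infinity.) Let $T^{N,\varphi}$ solve (1.2) with initial value $\varphi$. For all $t>0$ and $1\le q<\infty$,*
$$\mathbb E\sup_\varphi|T^{N,\varphi}(t)-X^N(t)|^q\le C_q(1+t^{-q}).$$
2. *(Ultraviolet limit.) The solutions $T^N$ with $T^N(0)=X^N(0)$ converge in probability in $C([0,\infty),H^s)$. Their limit $T$ is the pathwise unique solution of (1.5) with $T(0)=X^\infty(0)$.*
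3. *(Mixing.) There is $\gamma>0$ such that, for every $\varphi$ and every bounded functional $\Phi$ of a path on $[0,t_1]$ which is Lipschitz for $\sup_t|\cdot|$,*
$$\big|\mathbb E\,\Phi(T^{N,\varphi}(t+\cdot))-\mathbb E_{\mu_N}\Phi\big|\le Ce^{-\gamma t}\big(\|\Phi\|_\infty+\operatorname{Lip}\Phi\big).$$
*In particular the generator of (1.2) has spectral gap at least $\gamma$ in $L^2(\mu_N)$.*
4. *(Equilibrium.) The stationary solutions of (1.2) converge in law to a stationary reversible solution of (1.5). The measures $\mu_N$ converge on $H^s$, with all their moments, to its marginal $\mu$. The law of $T(t)$ tends to $\mu$ as $t\to\infty$. Neither $\mu$ nor the process $T$ is Gaussian, and $\mu$ is singular with respect to the law of $X^\infty(0)$.*

## 2. The melonic sector

Put $g=g_bZ_b$, $m^2=5e(0)$, $x(a)=e(a)-e(0)$ and $E_{\mathbf p}=m^2+\sum_{i=1}^4x(p_i)$. Subtracting from (1.3) its value at $a=0$ gives
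$$a^2=x(a)y(a),\qquad y(a)=\frac1{Z_b}+g\sum_{\mathbf p}\frac1{E_{\mathbf p}(E_{\mathbf p}+x(a))}.\tag{2.1}$$
The product $x(a)y(a)$ is a strictly increasing function of the value $x(a)$. Hence $x$ is even and increasing in $|a|$, and $y$ is decreasing in $|a|$. Moreover
$$y(a)=y(0)-gF_a,\qquad F_a=\sum_{\mathbf p}\frac{x(a)}{E_{\mathbf p}^2(E_{\mathbf p}+x(a))}.\tag{2.2}$$
Here $1/y(0)$ is the renormalized wave-function constant $Z_r$. The melonic four-point function at zero momentum is $-\lambda/(1+\lambda\sum E_{\mathbf p}^{-2})=-g/y(0)$. So if $Z_r=1$, then $m$ and $g$ are the renormalized mass and coupling.

The next bounds hold for any positive nonincreasing sequence $(y(a))_{a\ge1}$, with $x(a)=a^2/y(|a|)$. Write
$$y_j=y(2^j),\qquad x_j=x(2^j),\qquad\bar y_j=4^{-j}m^{-2}+\sum_{i\le j}4^{i-j}y_i .$$
Since $E_{\mathbf p}\ge x(|\mathbf p|)$, summing over dyadic shells gives
$$\sum_{|\mathbf p|\le2^{j+1}}E_{\mathbf p}^{-1}\lesssim4^j\bar y_j,\qquad\sum_{|\mathbf p|\ge a}E_{\mathbf p}^{-3}\lesssim a^{-2}y(a)^3 .\tag{2.3}$$
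Splitting the next sum at $|\mathbf p|=2^{j+1}$, we deduce
$$F_{2^{j+1}}-F_{2^j}=\sum_{\mathbf p}\frac{x_{j+1}-x_j}{E_{\mathbf p}(E_{\mathbf p}+x_j)(E_{\mathbf p}+x_{j+1})}\lesssim y_j\bar y_j .\tag{2.4}$$

### 2.1. Asymptotic freedom

**Proposition 2.1.** *On a renormalized trajectory, uniformly in large $N$,*
$$e(a)\asymp(1+a^2)\log(2+|a|),\qquad Z_b\asymp\lambda\asymp g_b^{-1}\asymp J .$$

*Proof.* For $|\mathbf p|\le2^j$ we have $E_{\mathbf p}\lesssim x_j$. Also $x_{j+1}\ge4x_j$. These terms of (2.4) give $y_j-y_{j+1}\gtrsim y_j^2$, hence $y_{j+1}^{-1}-y_j^{-1}\gtrsim1$. Thus $y_j$ and $\bar y_j$ are $O(1/(1+j))$.

By the upper bound in (2.4), there is $j_0$ independent of $N$ such that $y_{j+1}\ge y_j/2$ for $j\ge j_0$. Since $e_N$ converges, $y_{j_0}\gtrsim1$. It follows that $\bar y_j\lesssim y_j$, and (2.4) now gives $y_{j+1}^{-1}-y_j^{-1}\lesssim1$. So $y_j\asymp1/(1+j)$.

Finally, (2.1) at $a=N$ and (2.3) give $y_J(1-Cg\bar y_J)\le Z_b^{-1}\le y_J$. ∎

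### 2.2. Existence of trajectories

**Proposition 2.2.** *For every $m>0$ and every $g>0$ small enough, there is a renormalized trajectory with $Z_r=1$, renormalized mass $m$ and renormalized coupling $g$.*

*Proof.* Constants may depend on $m$. On the convex set of nonincreasing sequences with values in $(0,1]$, we claim that $y\mapsto F$ is Lipschitz for the norm $\sup_{a\ge1}|y(a)|/a$, uniformly in $N\le\infty$.

Consider an infinitesimal variation of $y$ of norm one. It changes $\log x(a)$ by at most $a/y(a)$. By (2.3), the derivative of $F_a$ in its explicit argument $\log x(a)$ is
$$\sum_{\mathbf p}\frac{x(a)}{E_{\mathbf p}(E_{\mathbf p}+x(a))^2}\lesssim y(a).$$
The variation changes $\log E_{\mathbf p}$, $\mathbf p\ne0$, by at most $|\mathbf p|/y(|\mathbf p|)$. This contributes at most $C\sum_{\mathbf p\ne0}|\mathbf p|^{-3}\min(1,a^2/|\mathbf p|^2)\lesssim a$. The claim follows.

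For small $g$, the map $y\mapsto\max(1-gF,1/(4N))$ is therefore a contraction on the nonincreasing sequences with values in $[1/(4N),1]$. By (2.3) and (2.4), its fixed point has $y_0\ge1/2$ and $y_{j+1}\ge y_j/2$. So the maximum is inactive, and $y=1-gF$.

Define $Z_b$ by (2.1) at $a=N$. It is positive, because $Z_b^{-1}\ge y_J(1-Cg)$. Then (2.1) holds for all $a$, with $y(0)=1$. Put $g_b=g/Z_b$, and define $m_b^2$ by (1.3) at $a=0$.

As $N\to\infty$, every pointwise limit point of $y$ is positive. By dominated convergence it solves $y=1-gF$ with $N=\infty$. By the claim there is only one such solution. ∎

From now on a renormalized trajectory is fixed.

## 3. Multiscale analysis

Sections 3, 4, 5.1 and 5.3 also apply to $J=\infty$, with $\lambda^{-1}=0$. Implicit constants are independent of $J$ and of the scale $k$.

### 3.1. Units and blocks

Fix an integer $k\ge1$ and put
$$K=2^k,\qquad\ell=\min(k,J),\qquad\delta=\ell^{-1/2}.$$
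Thus $\delta^2$ has the size of the running coupling. In the *units of scale $k$*, tensors are divided by $K$, $\rho$ by $K^2$, and $\lambda$ by $\ell$. The quantities $e$, $E$, $\sigma$ are divided by $\ell K^2$, and time is multiplied by $\ell K^2$. Equations (1.4) keep their form. The $X_{\mathbf n}$ are independent, with covariance
$$G_{\mathbf n}e^{-E(\mathbf n)|t-s|},\qquad G_{\mathbf n}=\frac{\delta^2}{K^4E(\mathbf n)} .$$
We use these units until the end of Section 5.1.

*Shell* $1$ is the set $\{|a|\le K\}$. For $L\in\{2,4,\dots\}$, shell $L$ is $\{KL/2<|a|\le KL\}$. By Proposition 2.1, $e\lesssim1$ on shell $1$, and $e\asymp L^2(1+k^{-1}\log_2L)$ on shell $L>1$.

A matrix splits into blocks $A_{LL'}$. A tensor splits into blocks $T_{\mathbf L}$, where $\mathbf L=(L_1,\dots,L_5)$. We denote by $L^*\ge L_{(2)}\ge L_{(3)}$ the three largest entries of $\mathbf L$. The *low block* is $\mathbf 1=(1,\dots,1)$. If $k\ge J$ it is the only block.

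We split $M=M^\le+M^>$ according as $|\mathbf p|\le K$ or $|\mathbf p|>K$. Colons denote subtraction of the expectation, so that ${:}M(X){:}=M(X)-\rho$.

### 3.2. Norms

Fix a sufficiently small absolute constant $\epsilon>0$. The notation $L^{\alpha+}$ stands for $L^{\alpha+C\epsilon}$ with $C$ absolute. It absorbs powers of $\log 2L$, and hence the number of blocks with a given largest entry.

For a function of time on an interval, let $\|f\|_0=\sup|f|$ and
$$\|f\|_+=\|f\|_0+\sup_{0<t-s\le1}\frac{|f(t)-f(s)|}{(t-s)^{2\epsilon}},\qquad\|f\|_-=\sup_{0<t-s\le1}\frac{|\int_s^tf|}{(t-s)^{1-\epsilon}} .$$
The last norm also makes sense for derivatives of Hölder functions. Young's inequality gives $\|B(f,f')\|_-\lesssim\|f\|_-\|f'\|_+$ for every bilinear map $B$ of norm one.

**Lemma 3.1 (Schauder estimate).** *Let $A$ be an operator with $\|A\|\lesssim\theta$ and $\|e^{-rA}\|\le e^{-r\theta}$, where $\theta\gtrsim1$. If $(\partial_t+A)u=f$ and $u,f$ vanish in the past, then $\|u\|_+\lesssim\theta^{-1+3\epsilon}\|f\|_-$.*

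*Proof.* Let $\|f\|_-=1$. The formula $u(t)=\int_0^\infty Ae^{-rA}\big(\int_{t-r}^tf\big)dr$ gives $|u|\lesssim\theta^{\epsilon-1}$. The equation then gives $|u(t)-u(s)|\lesssim|t-s|^{1-\epsilon}$ for $|t-s|\le\min(1,1/\theta)$. Together these imply the claim. ∎

By (1.1), the lemma applies to $E$ on each block $\mathbf L\ne\mathbf 1$, where it gains $(L^*)^{-2+}$. It also applies to $E+1$ on the low block.

For tensors $v,f$ and five-tuples of matrices $h,\tau$, define
$$\|v\|_{\mathcal V}=\sup_{\mathbf L}\frac{(L^*)^{5/4}}{L_{(2)}}\|v_{\mathbf L}\|_+,\qquad\|f\|_{\mathcal F}=\sup_{\mathbf L}(L^*)^{-3/5}\|f_{\mathbf L}\|_-,$$
$$\|h\|_{\mathcal B}=\sup_{L,L'}(L\vee L')^{1/5}\|h_{LL'}\|_0,\qquad\|\tau\|_{\mathcal D}=\sup_{L,L'}(L\vee L')^{1/6}\|\tau_{LL'}\|_- .$$

The blocks of the intermediate field grow, and we must keep track of two cancellations. Let $(\sigma T)^{c,L''}_{\mathbf L}$ be the part of $(\sigma_cT)_{\mathbf L}$ in which the summed index lies in shell $L''$. Put
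$$[\sigma]_{\rm op}=\sup_{L,L'}\frac{\|\sigma_{LL'}\|_-}{(L\vee L')^{0.51}},\qquad[\sigma]_{\rm tr}=\sup_{c,\;n\ge0}\frac{\|\sum_{|a|\le n}\sigma_{c,aa}\|_-}{K(1+n/K)^{5/6}},$$
$$[\sigma]_{\rm res}=\sup_{c,\;\mathbf L,\;L''>L^*}\frac{(L'')^{2/5}}{(L^*)^{5/2}}\,\|(\sigma X)^{c,L''}_{\mathbf L}\|_- .$$
Let $\|\sigma\|_{\mathcal S}$ be the sum of these three seminorms.

### 3.3. Products

We prove in Section 4 that, with high probability,
$$\|X_{\mathbf L}\|_+\lesssim\delta\,(L^*)^{-1/2+}L_{(2)}^{1/2}L_{(3)}\quad\text{for all }\mathbf L.\tag{X}$$
Suppose that $\mathbf L'$ differs from $\mathbf L$ in at most one colour, and let $R'$ be the largest entry of the two blocks. Then $L'_{(3)}\le L_{(2)}$ and $L'_{(2)}\le L^*$, so (X) implies
$$\|X_{\mathbf L'}\|_+\lesssim\delta\,L_{(2)}(L^*)^{1/2}(R')^{-1/2+}.\tag{3.1}$$

**Lemma 3.2 (Products).** *Assume (X). Then:*

(a) $\|\sigma v\|_{\mathcal F}\lesssim[\sigma]_{\rm op}\|v\|_{\mathcal V}$ *and* $\|M(v,v')\|_{\mathcal B}\lesssim\|v\|_{\mathcal V}\|v'\|_{\mathcal V}$.

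(b) $\|M^\le(v,X)\|_{\mathcal B}\lesssim\delta\|v\|_{\mathcal V}$ *and* $\|{:}M^\le(X){:}\|_{\mathcal B}\lesssim\delta^2$.

(c) $\|\tau\|_{\mathcal S}\lesssim\|\tau\|_{\mathcal D}$ *and* $[\tau]_{\rm res}\lesssim\delta\|\tau\|_{\mathcal D}$.

(d) $\|(\sigma X)_{\mathbf L}\|_-\lesssim(\delta[\sigma]_{\rm op}+[\sigma]_{\rm res})\,L_{(2)}(L^*)^{3/5}$.

(e) *The norms $\mathcal V$ and $\mathcal S$ at scale $k$ are equivalent to those at scale $k+1$.*

*Proof.* Normalize the norms on the right-hand sides to one.

(a) The term $(\sigma v)_{\mathbf L}^{c,L''}$ is $O((L^*)^{0.51})$ if $L''\le L^*$, and $O(L^*(L'')^{0.51-5/4})$ otherwise. In $M(v,v')$, a pair of blocks with largest entry $R'$ contributes at most $(R')^{-1/4}$. Both bounds can be summed.

(b) The blocks $(L,L')$ of $M^\le(v,X)$ and $M^\le(X)$ are $O(\delta L^{-5/4}(L')^{-1/2+})$ and $O(\delta^2(LL')^{-1/2+})$ respectively. The expectation of $M^\le(X)$ is diagonal. By Proposition 2.1 it is $O(\delta^2L^{-2})$ on shell $L$.

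(c) For the trace, sum $KL\cdot L^{-1/6}$ over shells. For the resonant seminorm, (3.1) bounds the relevant term by $\delta(L^*)^{3/2}(L'')^{-2/3+}$.

(d) By (3.1), the terms with $L''\le(L^*)^5$ sum to $O(\delta[\sigma]_{\rm op}L_{(2)}(L^*)^{0.55+})$. The others sum to $O([\sigma]_{\rm res}(L^*)^{1/2})$.

(e) Units and weights change by bounded factors. Each block at scale $k+1$ is a union of boundedly many blocks at scale $k$. The only quantity with no counterpart at scale $k+1$ is the resonant term with $\mathbf L=\mathbf 1$ and $L''=2$. By (X), it is bounded by $C[\sigma]_{\rm op}$. ∎

### 3.4. The effective vertex

We define three causal convolution operators by their Laplace symbols, in the variable $\zeta$ dual to time:
$$(\Pi\sigma)_{c,ab}=\sum_{|\mathbf p|>K}\frac{G_{a\mathbf p}+G_{b\mathbf p}}{\zeta+E(a,\mathbf p)+E(b,\mathbf p)}\,\sigma_{c,ab},\qquad\Gamma=(\lambda^{-1}+\Pi)^{-1},$$
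$$(D\sigma)_{c,ab}=\delta_{ab}\sum_{c'\ne c}\ \sum_{|\mathbf p|>K}\frac{2G_{a\mathbf p}}{\zeta+2E(a,\mathbf p)}\,\sigma_{c',p_{c'}p_{c'}} .$$
The operator $\Gamma$ acts entry by entry. It is the time-dependent sum of the melonic chains above scale $k$.

**Lemma 3.3 (Effective vertex).**

(a) *For $0<t-s\le1$,*
$$\Big|\int_s^t(\Gamma h)_{LL'}\Big|\lesssim(L\vee L')^{0+}(t-s)^{1-\epsilon/2}\sup_r|h_{LL'}(r)| .$$
*For random $h$, the same holds with $|\cdot|$ replaced by its $L^q(\mathbb P)$ norm. In particular $\|\Gamma h\|_{\mathcal D}\lesssim\|h\|_{\mathcal B}$.*

(b) *There is a number $\lambda_*\asymp1$ such that $\|(\Gamma h-\lambda_*h)_{11}\|_-\lesssim\delta^2\|h_{11}\|_0$.*

(c) $\|\Gamma D\sigma\|_{\mathcal D}\lesssim\delta^2[\sigma]_{\rm tr}$.

*Proof.* If $k\ge J$, then $\Pi=D=0$ and $\Gamma=\lambda\asymp1$. So let $k<J$. Regard the symbols of $\Pi$ and $\Gamma$ as functions of $\zeta$ and of the continuous variables $\alpha=e(a)\ge0$, $\beta=e(b)\ge0$.

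(a) Let $H=L\vee L'$ and $\operatorname{Re}\zeta\ge0$. All terms of $\lambda^{-1}+\Pi$ lie in one closed quadrant. The modulus of their sum is thus comparable to the sum of their moduli. We have $\lambda^{-1}\asymp k/J$. The terms with $|\mathbf p|\asymp2^i$, $k<i\le J$, contribute $O(k/i^2)$, and this order is attained when $2^{i-k}\ge2H+|\zeta|$. Hence
$$1\lesssim|\Gamma|\lesssim1+k^{-1}\log(2H+|\zeta|).\tag{3.2}$$
In particular $\Gamma$ is holomorphic with logarithmic growth in the right half-plane, so it is indeed causal.

Put $\zeta=i\omega$. In each term of $\Pi$, a derivative in $\omega$, $\alpha$ or $\beta$ gains a factor $(1+|\omega|)^{-1}$, $(1+\alpha)^{-1}$ or $(1+\beta)^{-1}$ respectively. By the quadrant property, derivatives of $\Gamma$ of any order gain the same factors.

On a block, $(\alpha,\beta)$ lies in a rectangle on which $1+\alpha$ and $1+\beta$ are comparable to the side lengths. Extend $\Gamma$ smoothly to a periodic function of $(\alpha,\beta)$ and expand it in a Fourier series. Each exponential multiplies $h$ on the left and on the right by diagonal unitary matrices. The coefficients are scalar symbols whose $n$-th derivatives are $O(H^{0+}(1+|\omega|)^{\epsilon/2-n})$, with summable constants.

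Cut such a symbol smoothly into pieces $1+|\omega|\asymp2^n$. The kernel of a piece has $L^1$ norm $O(H^{0+}2^{n\epsilon/2})$. For $n\ge1$ its primitive obeys the same bound times $2^{-n}$. We conclude by Minkowski's inequality and
$$\sum_n2^{n\epsilon/2}\min(t-s,2^{-n})\lesssim(t-s)^{1-\epsilon/2}.$$

(b) Let $\Pi_*$ and $\lambda_*$ be the values of $\Pi$ and $\Gamma$ at $\zeta=\alpha=\beta=0$. For $\alpha,\beta\lesssim1$,
$$|\Pi-\Pi_*|\lesssim\sum_{i>k}\frac k{i^2}\min\big(1,(1+|\omega|)4^{k-i}\big)\lesssim k^{-1}\log(2+|\omega|).$$
Likewise, any derivative of $\Pi$ of positive total order, and of order $n$ in $\omega$, is $O(k^{-1}(1+|\omega|)^{-n})$. Indeed the sum over $i$ is then geometric. Apply the argument of (a) to $\Gamma-\lambda_*=\lambda_*\Gamma(\Pi_*-\Pi)$.

(c) We cannot lose a logarithm here. The symbol $\lambda^{-1}+\Pi_{aa}$ is a Stieltjes function, so its reciprocal is a Bernstein function [SSV12, Theorem 7.3]. Since its growth is sublinear, there is a positive measure $\nu$ with
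$$\Gamma_{aa}(\zeta)=\Gamma_{aa}(0)+\int_0^\infty(1-e^{-\zeta r})\,\nu(dr).$$
The function $\theta e^{-\theta t}1_{t>0}$ differs from its translate by $r$ by $2(1-e^{-\theta r})$ in $L^1$. So the kernel $\kappa_E$ with symbol $\Gamma_{aa}(\zeta)/(E(\zeta+2E))$ satisfies
$$\|\kappa_E\|_{L^1}+E\|\partial_E\kappa_E\|_{L^1}\lesssim\Gamma_{aa}(2E)\,E^{-2}.$$
Let $a$ be in shell $L$, and let $\mathbf p$ be in a block $\mathbf P\neq(1,1,1,1)$. By (3.2), the right-hand side at $E=E(a,\mathbf p)$ is $O((L\vee P^*)^{-4})$.

Sum by parts in $|p_{c'}|$. In this variable $E(a,\mathbf p)$ is monotone, and on the block it varies by a bounded factor. Then sum over the other three indices. The block contributes to $\|(\Gamma D\sigma)_{c,aa}\|_-$ at most
$$C\delta^2[\sigma]_{\rm tr}\,(L\vee P^*)^{-4}\,P_{c'}^{5/6}\prod_{i\ne c,c'}P_i .$$
The sum over $\mathbf P$ is at most $C\delta^2[\sigma]_{\rm tr}\sum_{P^*}(P^*)^{23/6}(L\vee P^*)^{-4}\lesssim\delta^2[\sigma]_{\rm tr}L^{-1/6}$. Since $\Gamma D\sigma$ is diagonal, this proves (c). ∎

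## 4. Gaussian estimates

Besides (X), we need a bound on the fluctuations of the response of $M(X)$ to a matrix field.

Fix colours $c,c'$ and a block $\mathbf L$ with $L_i>1$ for some $i\ne c$. Let $\mathbf L'$ agree with $\mathbf L$ outside $c$, and let $\mathbf L''$ agree with $\mathbf L$ outside $c'$. Put $R'=L^*\vee L'_c$ and $R''=L^*\vee L''_{c'}$. On the block $\mathbf L$, write $e^{-rE}=e^{-r\theta}U(r)$ with $\theta=\min E\gtrsim(L^*)^2$. Then $U(r)$ is a tensor product of five diagonal contractions. For a matrix $A$ acting on colour $c'$, from shell $L''_{c'}$ to shell $L_{c'}$, define
$$Q_{s,t}(A)={:}M_c\big(U(|t-s|)AX_{\mathbf L''}(s),\,X_{\mathbf L'}(t)\big){:}\ .$$
We give the linear map $Q_{s,t}$ the norm $\sup_{|A|\le1}|Q_{s,t}(A)|$. The bound we need is
$$\sup_t\|Q_{\cdot,t}\|_+\lesssim\delta^2(L^*)^2(R'R'')^{-1/2+}\quad\text{for all such colours and blocks.}\tag{Q}$$

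**Proposition 4.1.** *Let $I$ be an interval of length at most $K^5$. Let $\chi$ be a deterministic measurable function vanishing outside $I$, with $|\chi|\le1$, and put $\sigma^\circ=\Gamma(\chi\,{:}M^>(X){:})$. Then (X), (Q) and*
$$\|\sigma^\circ\|_{\mathcal S}\lesssim\delta^2\tag{4.1}$$
*hold on $I$, outside an event of probability at most $C_qK^{-q}$ for every $q$.*

*Proof.* It suffices to treat time intervals of length two and take a union bound.

*The bound (X).* An $n_1\times n_2$ matrix with independent centred Gaussian entries of variance at most $\nu$ has norm $O(\sqrt{\nu(n_1\vee n_2)})$ in every $L^q$. For $\mathbf L\ne\mathbf 1$ we have $\nu\lesssim\delta^2K^{-4}(L^*)^{-2}$, and every flattening has sides $O(K^4L^*L_{(2)}L_{(3)}^2)$. For the low block, we split according to $|\mathbf n|\asymp2^i$ and obtain $\sum_{1\le i\le\ell}2^i/(K\sqrt i)\lesssim\delta$.

A time increment multiplies standard deviations by $O((L^*)^{0+}|t-s|^{3\epsilon})$. Kolmogorov's criterion then bounds $\mathbb E\|X_{\mathbf L}\|_+$ by the right-hand side of (X). By Gaussian concentration, twice this bound is exceeded with probability at most $\exp(-KL^*/C)$.

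*Two tools.* For the remaining quantities we prove bounds in every $L^q$, with a prefactor $K^{-1}$ in place of $\delta^2$. Markov's inequality and a union bound then lose only a power $\epsilon$ of $K$ and of the largest shell. This is enough, since $K^{-1/2}\lesssim\delta^2$.

We use the Hanson–Wright inequality [RuV13] in the following form. Let $\xi,\xi'$ be jointly Gaussian centred vectors whose covariances have norm at most one. Then $|{:}\langle\xi',B\xi\rangle{:}|\le C(\sqrt z\,\|B\|_{HS}+z|B|)$ with probability at least $1-Ce^{-z}$. Suppose $B$ depends multilinearly on at most three Euclidean unit vectors of dimension at most $d$. A union bound over nets of cardinality $e^{Cd}$ gives
$$\big\|\sup|{:}\langle\xi',B\xi\rangle{:}|\big\|_{L^q}\lesssim_q\sqrt d\,\sup\|B\|_{HS}+d\,\sup|B| .\tag{4.2}$$

*The bound (Q).* If $\mathbf L''=\mathbf 1$, the subtracted expectation vanishes, and (Q) follows from (X) and (3.1). Assume $\mathbf L''\ne\mathbf 1$, and fix $s,t$.

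First let $c=1$ and $c'=2$. Put $P=\max(L_3,L_4,L_5)$, and write $\tilde L=L\vee P$ for any shell $L$. Test $Q_{s,t}(A)$ against unit vectors $u,u'$, and absorb the first two factors of $U$ into $u$ and $A$. We obtain
$$\sum_{a,b,n,n'}\bar u_au'_bA_{nn'}\sum_{\mathbf r}U_{\mathbf r}\,{:}X_{an'\mathbf r}(s)\bar X_{bn\mathbf r}(t){:}\ ,\qquad|U_{\mathbf r}|\le1,$$
where $\mathbf r$ takes $O((KP)^3)$ values. The product of the standard deviations of the two fields is $O(\nu)$, where
$$\nu=K^{-4}(\tilde L_1\vee\tilde L''_2)^{-1}(\tilde L'_1\vee\tilde L_2)^{-1}.$$
Cut the ranges of $a,b,n,n'$ into pieces of size $O(KP)$. On each resulting box apply (4.2), with $A$ in the Hilbert–Schmidt unit ball. There $d\lesssim(KP)^2$, $\|B\|_{HS}\lesssim\nu(KP)^{3/2}$ and $|B|\lesssim\nu$, which gives $\nu(KP)^{5/2}$.

There are $O(P^{-4}\tilde L_1\tilde L_1'\tilde L_2\tilde L_2'')$ boxes, and $\|A\|_{HS}\lesssim(KL_2)^{1/2}|A|$. By the Cauchy–Schwarz inequality over boxes, $Q_{s,t}$ is bounded in $L^q$ by a constant times
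$$K^{-1}(PL_2)^{1/2}\,\frac{(\tilde L_1\tilde L''_2)^{1/2}}{\tilde L_1\vee\tilde L''_2}\,\frac{(\tilde L'_1\tilde L_2)^{1/2}}{\tilde L'_1\vee\tilde L_2}\ \le\ K^{-1}(L^*)^2(R'R'')^{-1/2}.\tag{4.3}$$

Next let $c=c'=1$. Now put $P=\max(L_2,\dots,L_5)$ and absorb $A$ into $u$. Two indices remain to be cut into pieces. On each box, $d\lesssim KP$, $\|B\|_{HS}\lesssim\nu(KP)^2$ and $|B|\lesssim\nu$, with $\nu=K^{-4}(\tilde L'_1\tilde L''_1)^{-1}$. The result is $K^{-3/2}P^{3/2}(\tilde L'_1\tilde L''_1)^{-1/2}$, which is at most the right-hand side of (4.3).

An increment of $Q$ over a time $r$, in $s$ or in $t$, is a sum of expressions of the same kind. In each of them one field, or one factor of $U$, is replaced by its increment. This multiplies the bound by $(R'R'')^{0+}r^{3\epsilon}$. Kolmogorov's criterion in two parameters proves (Q).

*The seminorms $[\sigma^\circ]_{\rm op}$ and $[\sigma^\circ]_{\rm tr}$.* The logarithm in Proposition 2.1 makes the following sum converge:
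$$\sum_{|\mathbf p|>K}\max_aG_{a\mathbf p}^2\lesssim K^{-4}\sum_{i>k}i^{-2}\lesssim K^{-4}.\tag{4.4}$$
Let $H=L\vee L'$. Apply (4.2) to ${:}M^>(X){:}_{LL'}$ at a fixed time, with $d\lesssim KH$, $\|B\|_{HS}\lesssim K^{-2}$ and $|B|\lesssim K^{-4}/H$. The norm of this block is $O(K^{-3/2}H^{1/2})$ in $L^q$. Lemma 3.3(a) and Kolmogorov's criterion give $\|\sigma^\circ_{LL'}\|_-\lesssim K^{-3/2}H^{1/2+}$ in $L^q$.

For a single entry, (4.4) and Lemma 3.3(a) give
$$\Big\|\int_s^t\sigma^\circ_{c,ab}\Big\|_{L^q}\lesssim_qK^{-2}H^{0+}(t-s)^{1-\epsilon/2}.\tag{4.5}$$
For fixed $c$, the diagonal entries are independent and centred. Their sum over $|a|\le n$ thus costs only a factor $\sqrt{2n+1}$. This is more than enough for $[\sigma^\circ]_{\rm tr}$, including the union bound over $n$.

*The seminorm $[\sigma^\circ]_{\rm res}$.* Fix an entry $(a,\mathbf p)$ of a block $\mathbf L$, and let $L''>L^*$. We must bound $\sum_b\int_s^t\sigma^\circ_{c,ab}X_{b\mathbf p}$, where $b$ runs over shell $L''$. In particular $b\ne a$. Write $\sigma^\circ_{c,ab}=\sigma'_b+\sigma''_b$, where $\sigma''_b$ is the contribution, if any, of the single term $X_{a\mathbf p}\bar X_{b\mathbf p}$.

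Put $Y_b=\int_s^t\sigma'_bX_{b\mathbf p}$. It is odd in the process $X_{b\mathbf p}$, on which $Y_{b'}$ does not depend for $b'\ne b$. So the $Y_b$ are orthogonal. The bound (4.5) also holds for $\sigma'_b$. With Kolmogorov's criterion and Young's inequality, it gives
$$\|Y_b\|_{L^2}\lesssim K^{-4}(L'')^{-1+}(t-s)^{1-3\epsilon/4}.$$
Hence $\sum_bY_b$ is $O(K^{-7/2}(L'')^{-1/2+}(t-s)^{1-3\epsilon/4})$ in $L^2$. The terms with $\sigma''_b$ are each smaller than the bound on $Y_b$ by a factor $K^{-2}/L''$, so the triangle inequality suffices for them.

All these variables lie in the Wiener chaoses of order at most three, so the bounds extend to $L^q$. Bound $|\cdot|$ by the $\ell^2$ norm over the $O((KL^*)^5)$ entries, and apply Kolmogorov's criterion. We get $\|(\sigma^\circ X)^{c,L''}_{\mathbf L}\|_-\lesssim K^{-1}(L^*)^{5/2}(L'')^{-1/2+}$ in $L^q$. This completes the proof of (4.1). ∎

## 5. Non-perturbative bounds

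### 5.1. Linear response

In this subsection all unknowns vanish before a time $t_0$, and norms are taken on $(-\infty,t_1]$. If $J=\infty$, sums over $\mathbf p$ are limits of dyadic partial sums, taken entrywise as distributions in time.

**Proposition 5.1.** *Assume (X) and (Q) on $[t_0,t_1]$. Let $\sigma$ be Hermitian, let $\mathsf n=\|v\|_{\mathcal V}+\|\sigma\|_{\mathcal S}+\|f\|_{\mathcal F}$ be finite, and suppose $(\partial_t+E)v=-\sigma X+f$. Then*
$$\|v-v_{\mathbf 1}\|_{\mathcal V}\lesssim\|\sigma\|_{\mathcal S}+\|f\|_{\mathcal F},\tag{5.1}$$
$$M(v,X)+M(X,v)=-\Pi\sigma-D\sigma+r,\qquad\|r\|_{\mathcal B}\lesssim\delta\,\mathsf n .\tag{5.2}$$
*The identity in (5.2) holds block by block in $\mathbf p$. The terms with $|\mathbf p|>KP$ contribute $O(P^{-1/7}\mathsf n)$ to each entry of $r$ and of $D\sigma$, uniformly in time. If moreover $\lambda^{-1}\sigma=M(v,X)+M(X,v)+h$, then*
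$$\|\sigma-\Gamma h\|_{\mathcal D}\lesssim\delta\,\mathsf n .\tag{5.3}$$

*Proof.* The bound (5.1) follows from Lemmas 3.1 and 3.2(d). The part $M^\le$ of (5.2) goes into $r$, by Lemma 3.2(b). Since $M(X,v)=M(v,X)^*$, it remains to study $M_c(v_{\mathbf L},X_{\mathbf L'})$, with $\mathbf L$, $\mathbf L'$ and $R'$ as in Section 4. Write
$$v_{\mathbf L}=(\partial_t+E)^{-1}\Big(f_{\mathbf L}-\sum_{c',\,L''>(R')^5}(\sigma X)_{\mathbf L}^{c',L''}-\sum_{c',\,L''\le(R')^5}(\sigma X)_{\mathbf L}^{c',L''}\Big).$$
By Lemma 3.1 and (3.1), the first two terms contribute at most
$$C\mathsf n\,\big[(L^*)^{3/5}+(L^*)^{5/2}(R')^{-2}\big]\,(L^*)^{-2+}\,\delta(L^*)^{3/2}(R')^{-1/2+}\lesssim\delta\,\mathsf n\,(R')^{-2/5+}.$$

In the third term, split the product of the two fields $X$ into its expectation and its fluctuation. The fluctuation gives $-\int_{t_0}^te^{-(t-s)\theta}Q_{s,t}(\sigma_{c'}(s))\,ds$, with the relevant block of $\sigma_{c'}$. By (Q), Young's inequality and Lemma 3.1, this is at most
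$$C\delta^2\mathsf n\,(R'R'')^{-1/2+}(R'')^{0.51}\lesssim\delta^2\mathsf n\,(R')^{-0.45+}.$$
Summing these bounds over blocks gives the assertions on $r$.

The expectation vanishes unless $\mathbf L''=\mathbf L'$. The restriction $L''\le(R')^5$ therefore removes none of it. For $c'=c$, its entry $(a,b)$ is
$$-\sum_{|\mathbf p|>K}G_{b\mathbf p}\int_{t_0}^te^{-(t-s)(E(a,\mathbf p)+E(b,\mathbf p))}\sigma_{c,ab}(s)\,ds .$$
Together with its adjoint, this gives $-\Pi\sigma$. For $c'\ne c$, the expectation forces $a=b$ and selects a diagonal entry of $\sigma_{c'}$. This gives $-D\sigma$.

The series for $\Pi\sigma$ converges entrywise in $\|\cdot\|_-$, because its kernels are summable in $L^1$. For the tail of $D\sigma$, sum by parts as in Lemma 3.3(c), without $\Gamma$ and using Lemma 3.1. This gives $O(P^{-1/6+}\mathsf n)$.

Finally, the last hypothesis reads $\sigma=\Gamma h+\Gamma r-\Gamma D\sigma$. So (5.3) follows from Lemma 3.3. ∎

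### 5.2. Coming down from infinity

On the low block, $E$ has no lower bound uniform in $k$. The damping must come from the cubic term.

**Lemma 5.2 (Maximum principle).** *Let $u$ be a $C^1$ function with values in the low block, such that*
$$\dot u=-Eu-\lambda_*M(u)u+r,\qquad|r|\le\varepsilon(1+|u|^2),$$
*where $\lambda_*\asymp1$ and $\varepsilon\le1$. Then $|u(t_0+t)|\lesssim\varepsilon^{1/3}+\min(t^{-1/2},|u(t_0)|)$.*

*Proof.* Up to $O(h^2)$, the tensor $u-h(E+\lambda_*M(u))u$ equals
$$\Big(\bigotimes_c(1-he)(1-h\lambda_*M_c(u))\Big)u .$$
For small $h>0$ all factors are contractions. In the flattening of colour $c$, the factor $1-h\lambda_*M_c(u)$ replaces each singular value $z$ of $u$ by $z-h\lambda_*z^3$. For small $h$ this function increases on $[0,|u|]$. So the displayed tensor has norm at most $|u|-h\lambda_*|u|^3$.

The upper right derivative of $|u|$ is therefore at most $-\lambda_*|u|^3+\varepsilon(1+|u|^2)$. This is at most $-\lambda_*|u|^3/2$ as soon as $|u|\ge C\varepsilon^{1/3}$. Comparison with the scalar equation concludes. ∎

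From now on, time intervals are given in the original units. We write $\mathcal N_k(I)$ for $\|v\|_{\mathcal V}+\|\sigma\|_{\mathcal S}$, computed on $I$ in the units of scale $k$.

**Theorem 5.3.** *For every small enough $\eta>0$ there is $k_0$ with the following property. Let $k\ge k_0$ and $k_0\le J<\infty$. Then, outside an event of probability at most $C_q2^{-qk}$,*

- *every solution of (1.4) on $[0,\infty)$ satisfies $\mathcal N_k([2^{-k},2^k])\le\eta$;*
- *the solution with $v(0)=0$ satisfies $\mathcal N_k([0,2^k])\le\eta$.*

*Proof.* Choose $k_0$ so that $\delta\le\eta^4$ whenever $k,J\ge k_0$. Implicit constants below do not depend on $\eta$. We work on the events of Proposition 4.1 at all scales from $k$ to $k\vee J$, for the two functions $\chi$ used below. We argue by downward induction on the scale.

*The case $k\ge J$.* There is only one block, $\lambda\asymp1$, and $|X|+|\rho|\lesssim\delta$. So $v$ satisfies the hypothesis of Lemma 5.2 with $\varepsilon\lesssim\delta$, whatever its initial value. In the units of scale $k$, the time $2^{-k}$ is at least $\delta^{-2}$. Hence $|v|\lesssim\delta^{1/3}$ after that time, and at all times if $v(0)=0$. By (1.4), $|\sigma|$ and $|\dot v|$ obey the same bound. Thus $\mathcal N_k\lesssim\eta^{4/3}$.

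*From $k+1$ to $k<J$.* By the induction hypothesis and Lemma 3.2(e), $\mathcal N_k(I)\lesssim\eta$ on $I=[2^{-k-1},2^k]$. Let $\chi$ rise linearly from $0$ to $1$ on the first half of $I$, and equal $1$ on the rest of $I$. In the units of scale $k$, $|\dot\chi|\lesssim\delta^2$. The pair $(\chi v,\chi\sigma)$ satisfies the hypotheses of Proposition 5.1, with
$$f=-\chi\sigma v+\dot\chi v,\qquad h=\chi\,{:}M^>(X){:}+h',\qquad h'=\chi\,{:}M^\le(X){:}+\chi M(v).$$
By Lemma 3.2, $\|f\|_{\mathcal F}+\|h'\|_{\mathcal B}\lesssim\eta^2$. By (5.3),
$$\chi\sigma=\sigma^\circ+\Gamma h'+\tau,\qquad\|\tau\|_{\mathcal D}\lesssim\delta .\tag{5.4}$$
Now (4.1), Lemmas 3.2(c) and 3.3(a), and (5.1) give
$$\|\chi\sigma\|_{\mathcal S}\lesssim\eta^2,\qquad[\chi\sigma]_{\rm res}\lesssim\delta,\qquad\|\chi(v-v_{\mathbf 1})\|_{\mathcal V}\lesssim\eta^2 .\tag{5.5}$$

It remains to improve the bound on $u=v_{\mathbf 1}$. We work on the interval where $\chi=1$. There, (5.4), (5.5) and Lemma 3.3(b) give $\|\sigma_{11}-\lambda_*M(u)\|_-\lesssim\eta^3$. Write the low block of (1.4) as $(\partial_t+E)u=-\lambda_*M(u)u+f_1$, with
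$$f_1=-(\sigma_{11}-\lambda_*M(u))u-(\sigma(v-u))_{\mathbf 1}-(\sigma X)_{\mathbf 1}.$$
By Young's inequality, Lemma 3.2(a),(d) and (5.5), each of these terms is $O(\eta^4)$ in $\|\cdot\|_-$.

Let $z$ solve $\dot z+z=f_1$, starting from zero at the midpoint of $I$. By Lemma 3.1, $\|z\|_+\lesssim\eta^4$. Then $u-z$ satisfies the hypothesis of Lemma 5.2 with $\varepsilon\lesssim\eta^4$. Since only $|\dot\chi|\lesssim\delta^2$ was used, we may shorten the rise of $\chi$ to $[2^{-k-1},\frac342^{-k}]$, and start $z$ at $\frac342^{-k}$. We fix this choice of $\chi$. The time left before $2^{-k}$ is at least of order $\delta^{-2}$ in the units of scale $k$. So $|u|\lesssim\eta^{4/3}$ on $[2^{-k},2^k]$, and the equation gives the same bound for $\|u\|_+$.

Together with (5.5), this yields $\mathcal N_k([2^{-k},2^k])\le C\eta^{4/3}\le\eta$.

If $v(0)=0$, repeat the argument with $I=[0,2^k]$ and $\chi=1_I$, extending $v$ and $\sigma$ by zero to negative times. The term $\dot\chi v$ is absent, and Lemma 5.2 is applied from time $0$ with zero initial value. ∎

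*Proof of Theorem 1.2(1).* Summing over blocks, the bound $\mathcal N_k\le\eta$ implies $|v|\lesssim2^k$ in the original units. For $t\le1$ and $2^k\ge2^{k_0}\vee t^{-1}$, we thus have $\mathbb P(\sup_\varphi|v(t)|>C2^k)\le C_q2^{-qk}$ for every $q$. This gives the moment bound. For $t>1$, move the origin of time to $t-1$. ∎

### 5.3. Stability

**Lemma 5.4.** *There is $\eta_1>0$ such that the following holds in the units of any scale with $\delta\le\eta_1$. Assume (X) and (Q) on $[t_0,t_1]$, and let $\|v\|_{\mathcal V}$, $\|v'\|_{\mathcal V}$, $\|\sigma'\|_{\mathcal S}$ be at most $\eta_1$ there. Let $w\in\mathcal V$ and a Hermitian $\tau\in\mathcal S$ vanish before $t_0$ and satisfy*
$$(\partial_t+E)w+w_{\mathbf 1}=-\tau(X+v)-\sigma'w+f,\qquad\lambda^{-1}\tau=M(w,X+v)+M(X+v',w).$$
*Then $\|w\|_{\mathcal V}+\|\tau\|_{\mathcal S}\lesssim\|f\|_{\mathcal F}$.*

*Proof.* Let $d=\|w\|_{\mathcal V}+\|\tau\|_{\mathcal S}$. Apply (5.3) with $h=M(w,v)+M(v',w)$. With Lemmas 3.2 and 3.3(a), it gives $\|\tau\|_{\mathcal S}\lesssim\eta_1(d+\|f\|_{\mathcal F})$. Thanks to the term $w_{\mathbf 1}$, Lemma 3.1 applies to every block. With Lemma 3.2(a),(d), it gives $\|w\|_{\mathcal V}\lesssim\|\tau\|_{\mathcal S}+\eta_1d+\|f\|_{\mathcal F}$. For small $\eta_1$ the terms in $d$ can be absorbed. ∎

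The difference $(w,\tau)=(v'-v,\sigma'-\sigma)$ of two solutions of (1.4) satisfies this system with $f=w_{\mathbf 1}$.

## 6. Removal of the cutoff

### 6.1. The limiting equation

**Definition 6.1 (Solution).** Let $X=X^\infty$. A solution of (1.5) is a random pair $(T,\sigma)$ on $[0,\infty)$, with $T=X+v$ and $\sigma$ Hermitian, such that:

(a) almost surely, $\mathcal N_k([0,t_1])\to0$ as $k\to\infty$, for every $t_1$;

(b) $(\partial_t+E)v=-\sigma(X+v)$ entrywise, the product being defined shell by shell as a Young product;

(c) every entry of $\mathcal M^R(T)$ tends to $0$ in $L^2_{\rm loc}(0,\infty)$, in probability.

The sums over shells in (b) converge by (a), as in the proof of Lemma 3.2.

**Proposition 6.2 (Pathwise uniqueness).** *Two solutions with the same noise and the same initial value coincide almost surely.*

*Proof.* Fix $t_1$. By Proposition 4.1 and the Borel–Cantelli lemma, (X) and (Q) hold on $[0,t_1]$ for all large $k$. By (a), we can choose $k$ so that the smallness hypotheses of Lemma 5.4 hold too.

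By Proposition 5.1, the difference of the two sums $\mathcal M^R$ converges entrywise in $\|\cdot\|_-$. By (c), its limit is zero. So the difference $(w,\tau)$ of the solutions satisfies the system of Lemma 5.4, with $\lambda^{-1}=0$ and $f=w_{\mathbf 1}$.

On an initial interval of length $h\le1$ in the units of scale $k$, we have $\|f\|_{\mathcal F}\le h^\epsilon\|w\|_{\mathcal V}$. For a small fixed $h$, Lemma 5.4 forces $w=0$ and $\tau=0$ on this interval. Iterating reaches $t_1$. ∎

### 6.2. Emergence of the constraint

**Lemma 6.3.** *For arbitrary solutions $T^N$ of (1.2), every $c,a,b$, every compact interval $I_0\subset(0,\infty)$ and every $\varepsilon>0$,*
$$\lim_{R\to\infty}\limsup_{N\to\infty}\ \mathbb P\big(\|\mathcal M^R_{c,ab}(T^N)\|_{L^2(I_0)}>\varepsilon\big)=0 .$$

*Proof.* Fix a large $k$ with $|a|,|b|\le K$ and $I_0\subset[2^{-k},2^k]$. We work on the event of Theorem 5.3, whose probability tends to one with $k$. We keep the units, the interval $I$ and the function $\chi$ of its proof. Constants may now depend on $k$, and we omit the indices $c,a,b$.

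For $K\le R\le N$, let $\Pi^R$ be the part of $\Pi$ with $|\mathbf p|\le R$. On $I$, put $\psi^R=\chi\mathcal M^R+\Pi^R(\chi\sigma)$. Since $\mathcal M^N=\lambda^{-1}\sigma$, we have $\chi\sigma=\Gamma\psi^N$. Hence
$$\chi\mathcal M^R=(\psi^R-\psi^N)+(1-\Pi^R\Gamma)\psi^N .\tag{6.1}$$
By the tail bounds in Proposition 5.1 and in the proof of Lemma 3.2(a),
$$\psi^N-\psi^R=\chi\sum_{|\mathbf p|>R}{:}X_{a\mathbf p}\bar X_{b\mathbf p}{:}+O(R^{-1/7}).$$
As in (4.4), the sum has variance $O(1/\log R)$ at each time. So the first term of (6.1) tends to zero in $L^2(I)$ in probability, uniformly in $N\ge R$.

For fixed $R$, the norm $\|\psi^R\|_+$ is bounded uniformly in $N$. It follows that the family $\psi^N$ is tight in $L^2(I)$. The symbol of $1-\Pi^R\Gamma$ is $\Gamma(\lambda^{-1}+\Pi-\Pi^R)$. By the quadrant property and (3.2), its modulus at $\zeta=i\omega$ is at most
$$C\min\big(1,\log(2+|\omega|)/\log R\big).$$
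By Plancherel's theorem, these operators tend to zero uniformly on compact subsets of $L^2$. This handles the second term of (6.1). ∎

### 6.3. Convergence

*Proof of Theorem 1.2(2).* By Proposition 2.1 and the convergence of $e_N$, we have $X^N\to X^\infty$ in probability. This holds in $C([0,\infty),H^s)$, and entrywise in $C^{2\epsilon}_{\rm loc}$.

By Theorem 5.3, the entries of $v^N$ are tight in $C^{3\epsilon/2}_{\rm loc}$, and the primitives of the entries of $\sigma^N$ are tight in $C^{1-5\epsilon/4}_{\rm loc}$. Consider a limit in law, taken jointly with $W$. We check Definition 6.1.

The norms $\mathcal N_k$ are lower semicontinuous for this convergence. So for each small $\eta$ and all large $k$, the limit satisfies $\mathbb P(\mathcal N_k([0,2^k])>\eta)\lesssim2^{-k}$. This gives (a). Young integrals are continuous for the above topologies, and the sums over shells converge uniformly in $N$. This gives (b). Lemma 6.3 gives (c).

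Now take two subsequences of cutoffs, and a joint limit in law of the corresponding solutions. It consists of two solutions of (1.5) with the same noise and the same initial value. They coincide, by Proposition 6.2. A sequence all of whose pairs of subsequences have further subsequences with joint limit on the diagonal converges in probability [GK96, Lemma 1.1]. So $(v^N,\sigma^N)$ converges in probability, entrywise and locally uniformly in time for $v^N$.

Finally $\sup_{t\le t_1}|v^N(t)|$ is tight. Hence $v^N$ converges in $C([0,\infty),H^{-1})$, and $T^N$ converges in $C([0,\infty),H^s)$. ∎

## 7. Equilibrium

### 7.1. Mixing, uniformly in the cutoff

*Proof of Theorem 1.2(3).* Choose $\eta$ much smaller than $\eta_1$, then $k_*$ large, and put $k_n=k_*+n$. These choices do not depend on $N$.

*Steering.* Let $T$ solve (1.2) from $\varphi$. Let $T'$ solve it from $\varphi'$, with the same noise and an additional drift $b$. We take $b=0$ on $[0,1)$. On $[n,n+1)$, $n\ge1$, we take
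$$b=-\ell K^2\,(T'-T)_{\mathbf 1},$$
where $\ell$, $K$ and the low block are those of scale $k_n$.

Let $\Omega_0$ be the event that both solutions have $\mathcal N_{k_1}([\frac12,1])\le\eta$. For $n\ge1$, let $\Omega_n$ be the event that (X), (Q) and the bound $\mathcal N_{k_n}\le\eta$ for $T$ hold at scale $k_n$ on $[n-\frac12,n+1]$. The event $\Omega_n$ is determined at time $n+1$. By Proposition 4.1 and Theorem 5.3, translated in time, $\mathbb P(\Omega_n^c)\le2^{-n-2}$.

Let $d_n$ be the norm of the difference $(w,\tau)$ on $[n-\frac12,n]$, at scale $k_n$. On $\Omega_0$ we have $d_1\le2\eta$. Suppose that $d_n\le2\eta$ and that $\Omega_n$ holds. We apply Lemma 5.4 twice.

First multiply $(w,\tau)$ by a function $\chi$ rising linearly from $0$ to $1$ on $[n-\frac12,n]$. After time $n$, the drift $b$ supplies exactly the term $w_{\mathbf 1}$ of the lemma. So the source $f$ is supported in $[n-\frac12,n]$, and it is $O(d_n)$. The norm of $(w,\tau)$ on $[n-\frac12,t]$ is thus $O(d_n)$, as long as that of $(v',\sigma')$ is at most $\eta_1$. At finite $N$ these norms are continuous in $t$. Since $\eta\ll\eta_1$, the bound extends to $t=n+1$.

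Next let $\chi$ rise on $[n,n+\frac12]$. Now the source is only $\dot\chi w$, which is $O(4^{-k_n}d_n)$. With Lemma 3.2(e), we get $d_{n+1}\le C4^{-k_n}d_n\le2^{-10}d_n$.

Returning to the original units costs at most a factor $C2^{5k_n}$. Therefore, on $\Omega_0\cap\dots\cap\Omega_n$ with $n\ge1$,
$$|T'-T|+\|b\|_2\le C_*2^{-n}\quad\text{on }[n,n+1).\tag{7.1}$$
We now truncate $b$ radially, so that $\|b\|_2\le C_*2^{-n}$ on $[n,n+1)$ always. This changes nothing on $\bigcap_n\Omega_n$.

*Change of measure.* By Girsanov's theorem, $T'$ solves (1.2) with a new Brownian motion under a measure $\mathbb Q=e^{\sum_n\xi_n}\mathbb P$. Here $\xi_n$ is the contribution of $[n,n+1)$, and $\mathbb E|\xi_n|\lesssim2^{-n}$. For $n\le\infty$ put
$$\pi_n=\prod_{j<n}1_{\Omega_j}\min(1,e^{\xi_j}),\qquad\pi'_n=\prod_{j<n}1_{\Omega_j}\min(1,e^{-\xi_j}).$$
Both sequences are adapted and nonincreasing, and $\pi_n\mathbb P=\pi'_n\mathbb Q$ on the events determined at time $n$. Hence, for $j\ge1$,
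$$p_j:=\mathbb E(\pi_{j-1}-\pi_j)=\mathbb E_{\mathbb Q}(\pi'_{j-1}-\pi'_j)\lesssim2^{-j}.$$
Moreover $\mathbb P(\bigcap_n\Omega_n)\ge\frac12$ and $\mathbb E\sum_n|\xi_n|\lesssim1$. So $\mathbb E\pi_\infty\ge p_*$, that is $\sum_jp_j\le1-p_*$, for some $p_*>0$ independent of $N$, $\varphi$ and $\varphi'$.

*Renewal.* Let $\|\Phi\|_\infty+\operatorname{Lip}\Phi\le1$. Let $\Delta(t)$ be the oscillation of the function $\varphi\mapsto\mathbb E\Phi(T^{N,\varphi}(t+\cdot))$. By the Markov property, $\Delta$ is nonincreasing.

Insert $1=\pi_\infty+\sum_j(\pi_{j-1}-\pi_j)$ in $\mathbb E\Phi(T(n+\cdot))$, and the primed identity in $\mathbb E_{\mathbb Q}\Phi(T'(n+\cdot))$. By (7.1), the terms with $\pi_\infty$ and $\pi'_\infty$ differ by $O(2^{-n})$. The terms with $j>n$ are $O(2^{-n})$ in total. For $j\le n$, the Markov property at time $j$ bounds the difference by $p_j\Delta(n-j)$. Thus
$$\Delta(n)\le C2^{-n}+\sup_{\varphi,\varphi'}\sum_{j=1}^np_j\Delta(n-j).$$
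Choose $\gamma\in(0,\log2)$ so small that $\sum_jp_je^{\gamma j}\le1-p_*/2$, uniformly. Induction gives $\Delta(n)\lesssim e^{-\gamma n}$. Integrating one initial condition against $\mu_N$ proves the mixing bound.

In particular, the semigroup applied to a bounded Lipschitz function of mean zero is $O(e^{-\gamma t})$ in $L^2(\mu_N)$. The semigroup is self-adjoint, so the spectral measure of such a function is supported in $[\gamma,\infty)$. These functions are dense among those of mean zero, which gives the spectral gap. ∎

### 7.2. The invariant measure

*Proof of Theorem 1.2(4).* Start (1.2) at time $-1$ from $\mu_N$. By Theorem 5.3 and the argument of Section 6.3, the resulting stationary processes are tight in $C([0,\infty),H^s)$. Each limit point is a stationary reversible solution of (1.5).

Let $\Phi$ be bounded, Lipschitz, and dependent on finitely many entries. By part (3),
$$\big|\mathbb E\Phi(T^N(t+\cdot))-\mathbb E_{\mu_N}\Phi\big|\le C_\Phi e^{-\gamma t}.$$
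By part (2), the first term converges as $N\to\infty$, for each $t$. Hence $\mathbb E_{\mu_N}\Phi$ is a Cauchy sequence, and the limit point is unique. The same inequality shows that the law of $T(t)$ tends to the marginal $\mu$, tightness being provided by part (1). By part (1) and invariance, all moments of $\mu_N$ in $H^s$ are bounded, so they converge.

By stationarity and Definition 6.1(c),
$$\sum_{|\mathbf p|\le R}\Big(|T_{0\mathbf p}|^2-\frac1{E(0,\mathbf p)}\Big)\longrightarrow0\quad\text{in }\mu\text{-probability.}\tag{7.2}$$
Suppose that $\mu$ is Gaussian. Like $\mu_N$, it is invariant under $T_{\mathbf n}\mapsto e^{i\sum_c\vartheta_c(n_c)}T_{\mathbf n}$, for arbitrary real functions $\vartheta_c$. Its entries are then independent, centred and circular. By (7.2), each $|T_{0\mathbf p}|^2$ is also a function of the other entries. It is therefore constant, hence zero. But then the sum in (7.2) tends to $-\infty$, a contradiction. So $\mu$ is not Gaussian. Limits of Gaussian laws are Gaussian, so the process $T$ is not Gaussian either.

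Under the law of $X^\infty(0)$, the terms of (7.2) are independent and centred, and their variances are summable. The series converges almost surely, and its sum has a density. Under $\mu$, a subsequence of the partial sums tends to zero almost surely. The two laws are thus mutually singular. ∎
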